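\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cP}{\mathcal{P}}

\title{Labeling Schemes of Size $\log n+O(1)$\\ for Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every proper minor-closed class of graphs has an adjacency labeling scheme of size $\log n+O(1)$. Equivalently, its $n$-vertex members are induced subgraphs of a single graph with $O(n)$ vertices. Adjiashvili and Rotbart gave a scheme of this size for outerplanar graphs of bounded degree, and Alstrup, Dahlgaard and Knudsen gave one for forests. The best previous second-order terms, all due to Rotbart, were $O(\log\log^* n)$ for outerplanar graphs and bounded treewidth, $O(\log\log n)$ for planar graphs, and $O(\sqrt{\log n\log\log n})$ for proper minor-closed classes in general.
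\end{abstract}

\section{Introduction}

An \emph{adjacency labeling scheme} stores a graph by giving each vertex a binary \emph{label}, so that two labels suffice to tell whether their vertices are adjacent. An \emph{encoder} computes the labels and a \emph{decoder} answers the queries. The \emph{size} of the scheme is the length of the longest label. A scheme of size $f(n)$ with distinct labels yields an \emph{induced-universal graph} with $O(2^{f(n)})$ vertices, that is, a graph containing all $n$-vertex members of the class as induced subgraphs~\cite{KNR}. Size $\log n+O(1)$ therefore corresponds to an induced-universal graph of linear size.

Adjiashvili and Rotbart~\cite{AR} reached this size for outerplanar graphs of bounded degree. We remove the degree bound, and we replace outerplanarity by an arbitrary excluded minor.

\begin{theorem}\label{thm:main}
For every fixed $t$, the $K_t$-minor-free graphs with at most $n$ vertices admit an adjacency labeling scheme of size $\log n+O(1)$ in which distinct vertices get distinct labels. The encoder runs in polynomial time and the decoder in time $(\log n)^{O(1)}$.
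\end{theorem}

\begin{corollary}\label{cor:universal}
Every proper minor-closed class, and in particular the class of planar graphs, has induced-universal graphs with $O(n)$ vertices.
\end{corollary}

Distinct labels require $\log n-O(1)$ bits, so both bounds are optimal up to the constants. The planar case is stated as an open problem in~\cite{RotB}. Table~\ref{tab:known} lists the best earlier bounds. The scheme is described in Section~\ref{sec:scheme}, and the proofs of the lemmas are in Appendix~\ref{apx:proofs}.

\begin{table}[ht]
\centering
\caption{Best previous label sizes. Theorem~\ref{thm:main} gives $\log n+O(1)$ in every row.}\label{tab:known}
\smallskip
\begin{tabular}{lll}
\textbf{Family} & \textbf{Previous size} & \textbf{Ref.}\\ \hline
Outerplanar, bounded degree & $\log n+O(1)$ & \cite{AR}\\
Forests & $\log n+O(1)$ & \cite{ADK}\\
Outerplanar; bounded treewidth & $\log n+O(\log\log^* n)$ & \cite{RotA}\\
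Planar; bounded genus; apex-minor-free & $\log n+O(\log\log n)$ & \cite{RotB}\\
$K_t$-minor-free & $\log n+O(\sqrt{\log n\log\log n})$ & \cite{RotB}
\end{tabular}
\end{table}

\subsection{Previous Work}

Bhatt, Chung, Leighton and Rosenberg~\cite{BCLR} constructed graphs with $O(n)$ edges that contain all bounded-degree trees and outerplanar graphs as subgraphs. Capalbo~\cite{Cap} did the same for bounded-degree planar graphs. Chung~\cite{Chung} showed how to turn such graphs into induced-universal ones, and the scheme of~\cite{AR} is built on the embedding of~\cite{BCLR}.

Without a degree bound, Alstrup and Rauhe~\cite{AlR} labeled forests with $\log n+O(\log^* n)$ bits, and Alstrup, Dahlgaard and Knudsen~\cite{ADK} with $\log n+O(1)$ bits. For treewidth $k$, Gavoille and Labourel~\cite{GL} obtained $\log n+O(k\log\log n)$. Rotbart~\cite{RotA} recently reduced this to $\log n+O(\log\log^* n)$ for fixed $k$.

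For planar graphs, the leading term fell from $2\log n$~\cite{GL} to $\frac43\log n$~\cite{BGP}, and then to $\log n$ in the work of Dujmovi\'c et al.~\cite{DEG}. The second-order term was improved to $O(\sqrt{\log n})$ by Gawrychowski and Janczewski~\cite{GJ} and to $O(\log\log n)$ by Rotbart~\cite{RotB}. For all proper minor-closed classes, Dujmovi\'c et al.~\cite{DGJ1,DGJ2} obtained $\log n+O((\log n)^{3/4})$, which~\cite{RotB} improves to the bound in Table~\ref{tab:known}. The known lower bounds for induced-universal graphs of planar graphs are linear~\cite{GaJ}.

\subsection{Preliminaries}

Logarithms are binary, and $[k]=\{1,\dots,k\}$. We fix $t\ge4$ and use four known results, in which $d_0\ge2$ and $c\ge 1$ are integers that depend only on $t$.

\begin{enumerate}[label=(T\arabic*)]
\item Every $K_t$-minor-free graph has a vertex of degree at most $d_0$ (Mader~\cite{Mad}). Hence it has an orientation with all outdegrees at most $d_0$.
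\item For every $L\ge2$, the vertices of a $K_t$-minor-free graph can be partitioned, in polynomial time, into $L$ possibly empty sets such that deleting any one of them leaves treewidth less than $cL$ (Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK}, refining~\cite{DeV}).
\item If a graph with nonnegative vertex weights has treewidth less than $k$, one can delete at most $k$ vertices so that every component has at most half of the total weight~\cite{RS}.
\item If every column of a real matrix has $\ell_1$-norm at most $\alpha$, one can multiply the columns by signs $\pm1$ so that every row sum has absolute value at most $2\alpha$ (Beck and Fiala~\cite{BF}).\footnote{We recall the proof, which is usually given for $0/1$ matrices. Start with all multipliers $0$, and call a column free while its multiplier lies in $(-1,1)$. Fewer rows than free columns have $\ell_1$-norm above $\alpha$ on the free columns. So we can move the free multipliers, keeping the sums of these rows at $0$, until one more column ceases to be free. Once a row has norm at most $\alpha$ on the free columns, its sum changes by at most $2\alpha$.}
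\end{enumerate}

We will apply (T3) repeatedly while the weights grow. To \emph{split} a component is to delete from it a set given by (T3).

\begin{lemma}\label{lem:split}
Let $T>0$. Consider any sequence of steps on a graph with nonnegative vertex weights, each of which increases a weight, deletes a vertex, or splits a component of weight more than $T$. If the final total weight, including that of deleted vertices, is $\Omega$, then there are at most $2\Omega/T$ splits.
\end{lemma}

\section{$\log n+O(1)$ Labeling Scheme for Minor-Free Graphs}\label{sec:scheme}

Throughout, $G=(V,E(G))$ is a $K_t$-minor-free graph with at most $n$ vertices, oriented by (T1). Rounding up, we assume that $n\ge4$ is a power of two.

\subsection{Our Methods}

We give every edge an address in a range of size $O(n)$. The tail of an edge will \emph{compute} this address from its label, and the head will \emph{recognize} it. To this end we group the edges into nested pieces whose sizes grow like a tower, and put each piece into an aligned block of addresses. Vertices that lie between large pieces are rare. We can therefore waste addresses around them, which frees some bits of their labels for side information. Three devices keep this information short.

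\emph{Shared bits.} For each bit position we cut the graph into small components, and each component chooses one value for that bit. The addresses that a vertex needs then nearly agree with a single string. Choosing the values by (T4) keeps the address range evenly loaded.

\emph{Boxes.} A vertex may meet many pieces. We gather most of them into a few intervals, which are all that the vertex has to locate.

\emph{Classes.} Inside such an interval, the vertex must still tell its own edges from the others. We lay out every block according to one of few patterns, and the name of the pattern fits into the side information.

Some ingredients are borrowed. Saving bits in the labels of separator vertices is the principle behind~\cite{BCLR,GL,AR}. Aligned identifiers, and rounding losses that are summable over the scales, come from~\cite{ADK}. Our pieces start from divisions in the style of Frederickson~\cite{Fre}. Choosing one value per cluster of a partition is a familiar device in metric embeddings; see, e.g.,~\cite{KL}. Our boxes are close in purpose to the wraps of~\cite{RotA}. There a label pays $O(\log\log^*n)$ bits for the nesting depth of such intervals, and our classes remove this cost.

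\subsection{Warm-Up: Labels of Size $\log n+O(\log\log n)$}

Shared bits alone give size $\log n+O(\log\log n)$. This argument is not used later, but it shows the main mechanism.

Let $L=\log n$, $\Lambda=16cL^2$ and $k=\lceil\log 2d_0\rceil$, and let $X_0,\dots,X_{L-1}$ be given by (T2). Each vertex has a height $H(v)$, initially $0$, and mass $2^{H(v)}$. Put $S_\ell=\{v:H(v)>\ell\}$. While a component of some $G-X_\ell-S_\ell$ has mass more than $\Lambda2^\ell$, split it by lifting at most $cL$ vertices to height $\ell+1$. Also lift every vertex reached from them by a directed path of $i$ edges to height at least $\ell+1-ik$. A split adds at most $cL2^{\ell+2}$ to the mass. By Lemma~\ref{lem:split} the final mass satisfies $\Omega\le n+8cL^2\Omega/\Lambda$, so $\Omega\le2n$.

For $\ell=L-1,\dots,0$, give a bit in position $\ell$ to every vertex of height at most $\ell$. Each component of $G-X_\ell-S_\ell$ chooses one bit, and each vertex of $X_\ell\setminus S_\ell$ chooses its own. Group these vertices by their higher bits. By (T4) we can choose the new bits so that each value gets at most half of the mass of each group, plus $\Lambda2^\ell$. By induction, the vertices of height at most $\ell$ with given bits in positions $\ell$ and above have mass at most $(2+\Lambda(L-\ell))2^\ell$. Hence $O(L^3)$ vertices share a given height and string, and a serial number among them completes an identifier of $\log n+O(\log\log n)$ bits.

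For an edge from $v$ to $u$, the two strings differ in at most two of their common positions, and $H(u)\ge H(v)-k$. So $O(\log\log n)$ further bits let $v$ compute the identifier of $u$.

\subsection{A Hierarchy of Pieces}

Let $d=d_0^3$, and let $z_0$ be a power of $16$ that is sufficiently large in terms of $t$. Put
\[
z_{j+1}=2^{z_j^2},\qquad m_j=z_j^{20},\qquad M_j=2^{m_j},\qquad \Lambda_j=z_{j+1}^{21},\qquad \varepsilon_j=z_j^{-1/4}.
\]
Let $N=M_0^2n$, and let $J$ be the largest index with $M_J^2\le N$. At the top we \emph{redefine} $M_{J+1}=2N$ and $m_{J+1}=\log 2N$, leaving $z_{J+1}$ unchanged. Then $2m_j\le m_{j+1}\le\Lambda_j$ for all $j\le J$. The \emph{positions of level $j$} are the integers $\ell$ with $m_j\le\ell<m_{j+1}$. When a level $j\le J$ is understood, we write
\[
z=z_j,\quad Z=z_{j+1},\quad M=M_j,\quad M'=M_{j+1},\quad \Lambda=\Lambda_j,\quad \varepsilon=\varepsilon_j .
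\]
Inequalities between these parameters are asserted for large $z_0$. In particular $\sum_j\varepsilon_j\le1/3$ and $(j+3)d\le z_j$.

Add a loop at every vertex, which has a tail but no head, and let $E$ be the set of all edges and loops. From now on loops count as edges. A vertex \emph{meets} a subset of $E$ if it is an end of one of its members.

\begin{definition}
A \emph{hierarchy} consists of sets $V=B_0\supseteq\dots\supseteq B_{J+1}=\emptyset$ and partitions $\cP_0,\dots,\cP_{J+1}$ of $E$ into \emph{pieces}. Here $\cP_0$ consists of the single edges and $\cP_{J+1}=\{E\}$. Each piece of $\cP_j$, $j\le J$, is a \emph{child} of a piece of $\cP_{j+1}$ that contains it, its \emph{parent}. Pieces of different levels are regarded as distinct. Every vertex that meets a piece either \emph{owns} it or \emph{visits} it. Two owners of a piece of $\cP_j$ are \emph{co-owners} at level $j$.

For $j\le J$, let $\Gamma_j$ be the bipartite graph on $B_j\cup\cP_j$ in which a vertex is adjacent to the pieces it meets. The hierarchy also specifies a linear order on $B_j$, a partition of $V(\Gamma_j)$ into sets $X_\ell$ indexed by the positions of level $j$, and a \emph{claim} $h_j(x)$ for each $x\in V(\Gamma_j)$, which is $0$ or a power of two.
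\end{definition}

A claim is an amount of address space that we are prepared to waste near $x$. The claims determine \emph{weights} $w$, \emph{fees} $g_j$ and \emph{masses} $\mu_j$. We set $w(p)=M_0$ for $p\in\cP_0$ and $g_0=0$. For $p\in\cP_j$, $u\in B_j$ and $P\in\cP_{j+1}$ we set
\begin{align*}
\mu_j(p)&=w(p)+h_j(p), \qquad\qquad g_{j+1}(u)=z^{10}\bigl(h_j(u)+g_j(u)\bigr),\\
w(P)&=(1+\varepsilon)\sum_{p\text{ child of }P}\mu_j(p)+\sum_{\substack{u\text{ visits }P\text{ and}\\ \text{owns a child of }P}}g_{j+1}(u),\\
\mu_j(u)&=\sum_{p\in\cP_j\text{ owned by }u}\mu_j(p)+\sum_{\substack{v=u,\text{ or }v\text{ a later}\\ \text{co-owner of }u}}\bigl(h_j(v)+g_j(v)\bigr).
\end{align*}
The weight of a piece will bound the space it needs, and the fee of a vertex pays for one visit. For a position $\ell$ of level $j$, let
\[
S_\ell=\{x\in V(\Gamma_j):\Lambda^7h_j(x)>2^\ell\}.
\]
The components of $\Gamma_j-X_\ell-S_\ell$ are the \emph{$\ell$-components}.

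\begin{lemma}\label{lem:hier}
There is a hierarchy with $w(E)\le M_{J+1}$ for the top piece, in which the following hold.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item At level $0$, an edge is visited by its tail and owned by its head. A visitor of a piece visits its parent. A vertex outside $B_j$ meets exactly one piece of $\cP_j$, and visits it.
\end{enumerate}
Moreover, for every $j\le J$:
\begin{enumerate}[label=\textup{(H\arabic*)},start=2]
\item A piece of $\cP_j$ has at most $d_0$ owners. A vertex visits at most $(j+1)d$ pieces of $\cP_j$, and has at most $d$ earlier co-owners at level $j$.
\item $g_j(u)\le M/z^{12}$ for $u\in B_j$. If $j\ge1$, then $w(p)\le M/z^{12}$ for $p\in\cP_j$.
\item All claims $h_j$ are at most $M'/\Lambda^7$. If $u\in B_j$ visits $p\in\cP_j$, then $h_j(u)\le h_j(p)$. If $u\in B_{j+1}$, then $h_j(u)\ge (M')^{1/16}$.
\item For each position $\ell$ of level $j$, every $\ell$-component has total mass at most $2^\ell/\Lambda^3$.
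\end{enumerate}
\end{lemma}

\subsection{The Encoder}

\subsubsection{Classes and Blocks}

List the owners of each piece of $\cP_j$ in the order of $B_j$. The $s$-th of them occupies \emph{slot} $s$.

We define classes and types from the bottom up. There is one \emph{class} of level $0$, which all pieces of $\cP_0$ have. A \emph{type} of level $j$ is a pair $(\gamma,\varphi)$ of a class of level $j$ and a map $\varphi:[d]\to[d]\cup\{\bot\}$. Let $p\in\cP_j$ have parent $P$. In the type of $p$, the class $\gamma$ is that of $p$, and $\varphi(s)$ is the slot in $p$ of the vertex that occupies slot $s$ in $P$. If there is no such vertex, or if it does not own $p$, then $\varphi(s)=\bot$.

A class of level $j+1$ is a map from $[z_j]$ to the types of level $j$. We say that it \emph{reserves} each of $z_j$ \emph{cells} for a type. The number $Y_j$ of types of level $j$ satisfies $Y_0=(d+1)^d$ and $Y_{j+1}=(d+1)^dY_j^{z_j}$. By induction,
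\[
Y_j\le\sqrt{z_j}.
\]
For $P\in\cP_{j+1}$, let $y_\tau(P)$ be the total mass of its children of type $\tau$, and let $y(P)=\sum_\tau y_\tau(P)$. As the class of $P$ we choose one that reserves, for every type $\tau$, at least
\begin{equation}\label{eq:class}
1+(z-2Y_j)\,y_\tau(P)/y(P)
\end{equation}
cells. This is possible because these numbers, rounded up, sum to at most $z$.

A \emph{dyadic interval} of size $2^i$ is a set of integers $[k2^i,(k+1)2^i)\subseteq[0,M_{J+1})$. Its \emph{address} consists of the bits its members share, those in positions $\ell\ge i$. The encoder gives each piece of $\cP_j$ a dyadic interval of size $M_j$ inside the interval of its parent. An interval given to one or more pieces of $\cP_j$ is a \emph{block} of level $j$, and we identify it with the set of these pieces. Every vertex that meets a piece of a block will either \emph{own} or \emph{visit} the block. We maintain three invariants for the blocks $a$ of level $j$.
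\begin{enumerate}[label=(A\arabic*)]
\item All pieces of $a$ have the same class. An owner of $a$ owns all of them, in the same slot.
\item $\sum_{p\in a}w(p)+\sum_ug_j(u)\le M_j$, where $u$ ranges over the visitors of $a$ that own a piece of $a$.
\item Every vertex visits at most $z_j^9$ blocks of level $j$.
\end{enumerate}
At level $J+1$ there is one block, without owners, and the invariants hold. In the next two subsections we assume them for level $j+1$ and construct the blocks of level $j$. We write $h=h_j$ and $\mu=\mu_j$.

\subsubsection{Packing Pieces into Boxes}

We gather the pieces of $\cP_j$ into \emph{objects}, which are bags and boxes. An object has a \emph{size} and an \emph{anchor} in $V(\Gamma_j)$. A \emph{bag} is a set of pieces that will end up in one block. A \emph{box} will get a dyadic interval of its own, and its size is a power of two that is at least $M$. The \emph{rank} $r(o)$ of an object $o$ is its size if it is a box, and $M$ if it is a bag.

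Each piece $p$ starts as an object with anchor $p$. If $j=0$ or $h(p)\ge M$, this is a \emph{plain box} of size $\max\{M,h(p)\}$. Otherwise it is a bag of size $w(p)$. In both cases the size is at most $\mu(p)$ and the rank is at least $h(p)$.

Fix a block $A$ of level $j+1$ and a type $\tau$, and consider the pieces of type $\tau$ whose parents are in $A$. The prefixes of their owner lists are the \emph{nodes} of a trie, whose root is the empty list. A node that ends in $u$ is a \emph{node of $u$}. It is determined by a set of earlier co-owners of $u$. So $u$ has at most $2^d$ nodes in this trie, and at most $2^dY_j\le z$ nodes in all tries of $A$ together.

Give the initial object of each piece to the node equal to its owner list. Process the nodes other than the root from the longest to the shortest. Each node passes its output to the node obtained by dropping its last vertex $u$. If $u$ owns $A$, the node outputs its input. Otherwise $u$ visits $A$, and the node is \emph{working}. Let $T$ be $h(u)$ plus the total size of the input.

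\begin{itemize}
\item If $T\ge z^6M$, the node is \emph{heavy}. Let $b\ge z^2M$ be the largest power of two not exceeding $T/z^4$. Objects of rank more than $b/z^2$, all of them boxes, are output unchanged. The other objects are put greedily into \emph{new boxes} of size $b$ with anchor $u$, and these are output. The \emph{load} of a new box, which is the total size of the objects put into it, is at most $(1-10/z)b$. For all new boxes but one it is at least $(1-11/z)b$.
\item If $T<z^6M$, the node is \emph{light}. Boxes are output unchanged. While two bags have size at most $M/(4z)$ each, we merge them and add their sizes. Then we increase the size of every bag by $g_j(u)$, make $u$ its anchor, and output it.
\end{itemize}

Finally, divide $A$ into $z$ dyadic intervals of size $M'/z$, its cells. The objects that reach the root are put into cells that the class of $A$ reserves for $\tau$. Cells and new boxes are \emph{containers}, and an object put directly into a container is \emph{placed}. Thus the placed objects are all the boxes, together with the bags in their final form. The anchor of an object is its only piece or a common owner of its pieces.

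\begin{lemma}\label{lem:boxes}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every bag has size at most $M/z$. A working node of $u$ outputs at most $5z^7$ objects, each of rank at least $h(u)/(2z^6)$. If $u\in B_{j+1}$, they are all boxes.
\item The cells can be filled so that every container of size $b$ has load at most $(1-10/z)b$ and holds only objects of rank at most $b/z^2$.
\item For $x\in V(\Gamma_j)$, the placed objects with anchor $x$, in all blocks together, have total size at most $\Lambda\mu(x)$.
\end{enumerate}
\end{lemma}

\subsubsection{Choosing the Addresses}

We now arrange the contents of all containers of level $j$ simultaneously.

\begin{lemma}\label{lem:place}
One can give every placed object $o$ a dyadic interval of size $r(o)$ inside the interval of its container, and every $x\in V(\Gamma_j)$ a bit $\sigma_\ell(x)$ for each position $\ell$ of level $j$, such that:
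\begin{enumerate}[label=\textup{(\alph*)}]
\item The objects in a container get disjoint intervals, except that bags of total size at most $M$ may get the same interval.
\item $\sigma_\ell$ is constant on each $\ell$-component, and is $0$ on $X_\ell\cup S_\ell$.
\item Let $o$ have anchor $x$ and lie in a container of size $b$. If $\Lambda^2r(o)\le2^\ell<b/\Lambda^2$ and $x\notin X_\ell\cup S_\ell$, then bit $\ell$ of the address of $o$ is $\sigma_\ell(x)$.
\end{enumerate}
\end{lemma}

A piece in a placed bag gets the interval of that bag. A piece in a plain box gets the first interval of size $M$ in that box. This defines the blocks of level $j$. Let $a\subseteq A$ be such a block, and let $u$ meet a piece of $a$. Then $u$ \emph{owns} $a$ if it owns $A$, or if $a$ lies in a box output by a working node of $u$. Otherwise $u$ \emph{visits} $a$. In particular, a visitor of $a$ visits $A$.

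\begin{lemma}\label{lem:blocks}
The blocks of level $j$ satisfy \textup{(A1)--(A3)}. If $u$ visits $a$, then $a$ contains a piece visited by $u$ or the pieces of a bag output by a working node of $u$. A block of level $0$ consists of one edge, whose tail visits it and whose head owns it.
\end{lemma}

\subsubsection{The Final Labels}

For $u\in B_j$ and each block $A$ of level $j+1$ that it visits, $u$ keeps the following \emph{references of level $j$}. Addresses are taken relative to $A$, so they involve only positions of level $j$.
\begin{itemize}
\item A \emph{block reference} for each block of level $j$ in $A$ that $u$ visits. It gives the address of the block.
\item A \emph{box reference} for each box output by a working node of $u$ in $A$. It gives the size and address of the box, the common class of its pieces, and the common slot of $u$ in them.
\end{itemize}

\begin{lemma}\label{lem:refs}
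A vertex $u\in B_j$ has at most $z^9$ references of level $j$ in each block $A$. Given the bits $\sigma_\ell(u)$ in the positions of level $j$, each of them can be recovered from $z^5$ further bits.
\end{lemma}

Let $u\in B_j\setminus B_{j+1}$. By (H1) and (A1), it meets a single block $A_u$ of level $j+1$ and visits it. If $j\ge1$, then (H4) gives $u\in S_\ell$, and hence $\sigma_\ell(u)=0$, for $m_{j-1}\le\ell<m_j/16$. These bits need not be stored, which makes room for the references. The label of $u$ is the concatenation of:
\begin{enumerate}
\item the number $j$, in unary;
\item the address of $A_u$, in $m_{J+1}-m_{j+1}$ bits;
\item the bits $\sigma_\ell(u)$ for $\max\{m_0,m_j/16\}\le\ell<m_{j+1}$;
\item all references of $u$, of levels $j,\dots,0$, in self-delimiting form. Those of levels $j$ and $j-1$ are compressed by Lemma~\ref{lem:refs}, and the others are written in full. Each reference of a level below $j$ also carries the index of the block reference to its enclosing block $A$.
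\end{enumerate}

\begin{lemma}\label{lem:size}
Parts 1 and 4 take at most $m_j/16$ bits together.
\end{lemma}

Parts 2 and 3 take at most $m_{J+1}-m_j/16$ bits. So we can pad every label to exactly
\[
m_{J+1}=\log n+2m_0+1=\log n+O(1)
\]
bits. The decoder learns $n$, and with it all parameters, from this length.

\subsection{Decoding}

From the label of $u$ the decoder recovers the full addresses of all referenced blocks and boxes, starting from $A_u$ and going down. By Lemma~\ref{lem:blocks}, the block references of level $0$ give exactly the addresses of the edges with tail $u$. They include the loop at $u$, so distinct vertices have distinct labels.

Given the label of $u$ and the address of an edge $e$, the \emph{head test} looks for a box reference of $u$ whose interval contains this address. If there is none, it rejects. Otherwise it takes one, say of level $i$, with class $\gamma$ and slot $s$. While $i>0$, it does the following. The bits of the address in the highest $\log z_{i-1}$ positions of level $i-1$ name a cell, which $\gamma$ reserves for a type $(\gamma',\varphi)$. If $\varphi(s)=\bot$, the test rejects. Otherwise it replaces $(i,\gamma,s)$ by $(i-1,\gamma',\varphi(s))$. On reaching $i=0$, it accepts.

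\begin{lemma}\label{lem:decode}
The head test accepts if and only if $u$ is the head of $e$.
\end{lemma}

Given the labels of $u$ and $v$, the decoder runs the head test for $u$ on each edge with tail $v$, and vice versa. It reports that $u$ and $v$ are adjacent if and only if some test accepts. This takes time polynomial in the label length.

\subsection{Computing the Labels}

The proofs of the lemmas are constructive. The partitions of (T2) and the signs of (T4) can be found in polynomial time. For (T3) we use the constant-factor approximation of treewidth in minor-free graphs~\cite{FHL}, which only changes $c$. The process in the proof of Lemma~\ref{lem:hier} makes $O(n\log n)$ moves per level. There are $O(\log n)$ types per level, and all remaining steps are greedy. So the encoder runs in polynomial time, which completes the proof of Theorem~\ref{thm:main}.

\subsection{Special Cases and Limitations}

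Every proper minor-closed class excludes some $K_t$. Take the strings of length $m_{J+1}$ as vertices, and join two of them if they are well-formed labels that the decoder reports as adjacent. This gives Corollary~\ref{cor:universal}. It covers outerplanar graphs of any degree, graphs of bounded treewidth, planar graphs and graphs of bounded genus.

We have not tried to optimize the running times, which are weaker than the $O(n\log n)$ encoding and $O(\log\log n)$ decoding of~\cite{AR}. Our additive constant is very large. In particular, we do not settle the question of~\cite{GL} whether it can be taken linear in the treewidth. Finally, the proof contracts pieces, so it does not apply to classes such as $k$-planar graphs, for which the bound of~\cite{RotB} remains the best we know.

\appendix
\section{Missing Proofs}\label{apx:proofs}

\subsection{Proof of Lemma~\ref{lem:split}}

Let $\Phi$ be the sum of $\max\{0,W-T/2\}$ over the weights $W$ of the current components. A deletion does not increase $\Phi$, and increasing a weight by $\delta$ increases $\Phi$ by at most $\delta$. So the initial value of $\Phi$ and all its increases sum to at most $\Omega$.

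Suppose we split a component of weight $W>T$, which contributed $W-T/2$. The new components contribute $0$, at most $W/2-T/2$, or at most $W-T$, according as none, one or several of them weigh more than $T/2$. In each case $\Phi$ drops by at least $T/2$. Since $\Phi\ge0$, the lemma follows. \qed

\subsection{Proof of Lemma~\ref{lem:hier}}

We build the levels from the bottom up. Besides the stated properties, we maintain that $\Gamma_j$ is $K_t$-minor-free and that, for $j\le J$,
\begin{equation}\label{eq:totals}
W_j:=\sum_{p\in\cP_j}w(p)\le\Bigl(1+3\sum_{i<j}\varepsilon_i\Bigr)N\le2N,\qquad \sum_{u\in B_j}g_j(u)\le N/z_j^{12}.
\end{equation}
Level $0$ is prescribed by (H1). The graph $\Gamma_0$ arises from $G$ by subdividing the edges and adding pendant vertices, so it is $K_t$-minor-free. A vertex visits at most $d_0+1\le d$ pieces, and $W_0=M_0|E|\le N$.

Suppose that $B_j$, $\cP_j$ and the roles at level $j$ are given, where $j\le J$. We construct the order on $B_j$, the sets $X_\ell$, the claims $h=h_j$, and level $j+1$. Note that $\Gamma_j$ has at most $n+|E|\le N$ vertices. A piece $p$ has at most $w(p)/M_0$ edges, and hence at most $M$ neighbors in $\Gamma_j$.

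\paragraph{The order and the sets $X_\ell$.}
Number the owners of each piece arbitrarily. For two fixed numbers, join the two owners with these numbers in every piece that has both. The resulting graph is a minor of $\Gamma_j$, so by (T1) each of its subgraphs has at most $d_0$ times as many edges as vertices. The co-owner graph is the union of $\binom{d_0}2$ such graphs. Hence each of its subgraphs has a vertex of degree at most $d$, which gives the order in (H2).

The sets $X_\ell$ come from (T2) with $L=m_{j+1}-m_j\le\Lambda$. Thus each $\Gamma_j-X_\ell$ has treewidth less than $c\Lambda$.

\paragraph{Provisional pieces.}
If $j=J$, let $B^\circ=\emptyset$, and let $E$ be the only provisional piece, visited by all vertices.

If $j<J$, apply (T2) to $\Gamma_j$ with $L=(M')^{1/8}$ and delete the smallest part. Then, with unit weights, split components until none has more than $L^2$ vertices. By Lemma~\ref{lem:split} we delete at most $(2c+1)N/L$ vertices of $\Gamma_j$ in total. Let $B^\circ$ consist of the deleted vertices of $B_j$ and the neighbors of the deleted pieces. Then
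\[
|B^\circ|\le(2c+1)MN/(M')^{1/8},
\]
and every component of $\Gamma_j-B^\circ$ has at most $(M')^{1/4}$ vertices. Each component contains a piece, and the union of its pieces is a \emph{provisional piece}.

Contract these components and orient the resulting minor of $\Gamma_j$ by (T1). A vertex $u\in B^\circ$ owns a provisional piece $P$ if there is an edge directed from $P$ to $u$ and $u$ visits no child of $P$. Every other vertex that meets $P$ visits it. So $P$ has at most $d_0$ owners, and a vertex visits at most $(j+1)d+d_0$ provisional pieces.

\paragraph{The claims.}
Start with $h=0$. To \emph{raise} $x\in V(\Gamma_j)$ to a value $\nu$ is to replace $h(x)$ by $\max\{h(x),\nu\}$ and, if $x\in B_j$, to do the same for the pieces that $x$ visits. This adds at most $z\nu$ to the sum of the claims. Masses, the sets $S_\ell$ and the weights of provisional pieces are always computed from the current claims, so they only grow.

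First raise all vertices of $B^\circ$ to $(M')^{1/16}$. Then make the following moves as long as possible.
\begin{itemize}
\item If an $\ell$-component has mass more than $2^\ell/\Lambda^3$, split it. That is, raise the at most $c\Lambda$ vertices given by (T3) to $2^{\ell+1}/\Lambda^7$, which puts them into $S_\ell$.
\item If $j<J$ and an undissolved provisional piece has weight more than $(M')^{1/2}$, \emph{dissolve} it, and raise the vertices of $B_j$ in its component to $(M')^{1/16}$.
\end{itemize}
Each move enlarges some $S_\ell$ or dissolves a new piece, so the process ends.

Let $B_{j+1}$ consist of $B^\circ$ and the vertices of $B_j$ in the components of dissolved pieces. The pieces of $\cP_{j+1}$ are the undissolved provisional pieces and the children of the dissolved ones. Each of the latter keeps its owners and visitors from level $j$, and its owners lie in $B_{j+1}$.

Now (H4) and (H5) hold at level $j$. Property (H1) and the bounds on owners and visits in (H2) hold at level $j+1$. For $j<J$, the graph $\Gamma_{j+1}$ arises from $\Gamma_j$ by contracting the undissolved components, so it is $K_t$-minor-free.

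\paragraph{The claims are small.}
Let $\beta$ be the final sum of the claims. A vertex visits at most $z$ provisional pieces, and at most $z$ pieces of $\cP_{j+1}$. So each of these two families has total weight at most
\begin{equation}\label{eq:next}
(1+\varepsilon)(W_j+\beta)+z^{11}\bigl(\beta+N/z^{12}\bigr)\le z^{12}(N+\beta).
\end{equation}
If $j<J$, then at most $z^{12}(N+\beta)/(M')^{1/2}$ pieces are dissolved, and each adds at most $(M')^{1/4}$ vertices to $B_{j+1}$. Hence $|B_{j+1}|\le M^2(N+\beta)/(M')^{1/8}$. As $\log M'=2^{20z^2}$, the raises of these vertices contribute at most
\[
zM^2(N+\beta)/(M')^{1/16}\le(N+\beta)/(4\Lambda)
\]
to $\beta$. If $j=J$, there are no such raises.

By (H2) and \eqref{eq:totals}, the final total mass is $\Omega\le3(d+1)(N+\beta)$. By Lemma~\ref{lem:split} there are at most $2\Omega\Lambda^3/2^\ell$ splits at position $\ell$. Each contributes at most $c\Lambda z\,2^{\ell+1}/\Lambda^7$. Summing over at most $\Lambda$ positions, the splits contribute at most
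\[
4cz\Omega/\Lambda^2\le(N+\beta)/(4\Lambda).
\]
Therefore $\beta\le(N+\beta)/(2\Lambda)$, and so $\beta\le N/\Lambda$.

\paragraph{Weights and fees at level $j+1$.}
The left side of \eqref{eq:next} is now at most $W_j+3\varepsilon N$. This gives the first bound in \eqref{eq:totals} for $j+1$. For $j=J$ it gives $w(E)\le2N=M_{J+1}$.

Let $j<J$. An undissolved piece weighs at most $(M')^{1/2}$. A piece that comes from dissolving has a single child $p$, and none of its visitors owns $p$. So it weighs $(1+\varepsilon)\mu_j(p)\le2(M+M'/\Lambda^7)$. Both bounds are at most $M'/Z^{12}$.

For $u\in B_{j+1}$ we have $g_j(u)\le M\le h(u)$, so $g_{j+1}(u)\le2z^{10}h(u)$. Each such fee is at most $2z^{10}M'/\Lambda^7\le M'/Z^{12}$, and their sum is at most $2z^{10}\beta\le N/Z^{12}$. This proves (H3) and \eqref{eq:totals} at level $j+1$. \qed

\subsection{Proof of Lemma~\ref{lem:boxes}}

(a) Initial bags and freshly merged bags have size at most $M/(2z)$. A bag passes at most $d$ light nodes, and by (H3) each adds at most $M/z^{12}$. So its size stays at most $M/z$.

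The output of a heavy node has total size at most $T/(1-11/z)+b\le(1+13/z)T$. It consists of boxes of size at least $b/z^2\ge T/(2z^6)$. So there are at most $4z^6$ of them, and each has rank at least $h(u)/(2z^6)$.

A light node outputs at most $z^6$ boxes and at most $4z^7+1$ bags, of total size at most $T+5z^7g_j(u)$. All have rank at least $M>h(u)/z^6$. If $u\in B_{j+1}$, then $h(u)\ge z^6M$ by (H4), so all its working nodes are heavy.

\medskip
For (b) and (c) we draw a consequence of these size bounds. Consider the subtree of the trie at some node. Let $Q$ be the set of pieces given to nodes of this subtree, and let $U$ be the set of vertices with a working node in it. By induction along the trie, the total size leaving the node is at most
\begin{equation}\label{eq:out}
(1+13/z)^d\Bigl(\sum_{p\in Q}\mu(p)+5z^72^d\sum_{v\in U}\bigl(h(v)+g_j(v)\bigr)\Bigr).
\end{equation}
The same bound holds for the value $T$ at a working node, and for the total size reaching the root.

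\medskip
(b) New boxes have the stated properties by construction, so consider the root of the trie of $A$ and $\tau$. A vertex $v\in U$ visits $A$ and owns a child of some $P\in A$. If $v$ visits $P$, then $g_{j+1}(v)$ is a term of $w(P)$. Otherwise it is a term of the second sum in (A2). Hence (A2) gives
\[
(1+\varepsilon)\sum_{P\in A}y(P)+z^{10}\sum_{v\in U}\bigl(h(v)+g_j(v)\bigr)\le M'.
\]
So the second term in the large parentheses of \eqref{eq:out} is at most $M'/z^2$. Let the common class of the pieces of $A$ reserve $k\ge1$ cells for $\tau$. By \eqref{eq:class} and $2Y_j\le2\varepsilon^2z$, the first term is
\[
\sum_{P\in A}y_\tau(P)\le\frac{(k-1)M'}{(1+\varepsilon)(z-2Y_j)}\le\frac{k-1}{1+\varepsilon/2}\cdot\frac{M'}z .
\]
Since $\varepsilon$ is much larger than $d/z$, the total size reaching the root is at most
\[
\Bigl(1+\frac{26d}z\Bigr)\Bigl(\frac{k-1}{1+\varepsilon/2}+\frac1z\Bigr)\frac{M'}z\le\Bigl(1-\frac{11}z\Bigr)k\,\frac{M'}z .
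\]
The same estimates give $T\le M'$ at every working node, so new boxes have size at most $M'/z^4$. Other objects have rank at most $\max\{M,M'/\Lambda^7\}\le M'/z^3$. Fill the $k$ cells one by one, moving on when the load reaches $(1-11/z)M'/z$. All objects fit, and no load exceeds $(1-10/z)M'/z$.

\medskip
(c) The only object that can have a piece $p$ as its anchor is the initial object of $p$, whose size is at most $\mu(p)$. A placed object with anchor $u\in B_j$ is an output of a working node of $u$. For such a node, $u$ owns all of $Q$, and $U$ consists of $u$ and later co-owners of $u$. So \eqref{eq:out} is at most $z^8\mu(u)$. By (A3) for level $j+1$, the vertex $u$ has at most $Z^9z$ working nodes. Finally, $Z^9z^9\le\Lambda$. \qed

\subsection{Proof of Lemma~\ref{lem:place}}

\paragraph{Compartments.}
Consider a container of size $b$. Sort its objects into \emph{kinds}: the bags form one kind, and the boxes of each size form another. There are at most $m_{j+1}\le\Lambda$ kinds. Put the objects of a kind with rank $r$ greedily into \emph{compartments} of size $q=\max\{b/\Lambda^2,zr\}$. An object has size at most $q/z$. So we can keep every load at most $(1-3/z)q$, and all loads of this kind but one at least $(1-4/z)q$.

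The ranks are powers of two that are at most $b/z^2$. Hence the values $q$ of the different kinds sum to at most $b/\Lambda+3b/z\le4b/z$. All compartments together have size at most
\[
\frac{1-10/z}{1-4/z}\,b+\frac{4b}z\le b .
\]
Their sizes are powers of two, so they fit into the container as disjoint dyadic intervals.

\paragraph{Halving.}
An object of rank $r$ in a compartment of size $q$ is \emph{active} at position $\ell$ if $\Lambda^2r\le2^\ell<q$. We go through the positions $\ell$ of level $j$ in decreasing order, and choose bit $\ell$ for the active objects of all containers at once. Before this step, an active object has been confined to a dyadic subinterval of size $2^{\ell+1}$ of its compartment.

Form a matrix with one row for each such subinterval. Each $\ell$-component has a column, which represents all active objects anchored in it. Each active object anchored in $X_\ell\cup S_\ell$ has a column of its own. An entry is the total size of the objects of its column in the subinterval of its row. Every column has $\ell_1$-norm at most $2^\ell/\Lambda^2$. For components this follows from (H5) and Lemma~\ref{lem:boxes}(c), and for single objects it follows from being active.

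Choose signs by (T4), and read each sign as bit $\ell$ of the objects in its column. For an $\ell$-component, let this bit also be the value of $\sigma_\ell$ on it. Set $\sigma_\ell=0$ on $X_\ell\cup S_\ell$. This gives (b) and (c).

Each half of a subinterval receives at most half of its load plus $2^\ell/\Lambda^2$. So the ratio of load to size grows by at most $\Lambda^{-2}$ per position, and by at most $1/\Lambda\le1/z$ in total.

\paragraph{The last bits.}
Now the objects of a kind with rank $r$ are confined to subintervals of size $\min\{q,\Lambda^2r\}\ge zr$. Each subinterval is loaded to at most a fraction $1-2/z$ of its size. Boxes of size $r$ can therefore be given distinct dyadic intervals of size $r$ within it. Bags have size at most $M/z$. We put them into intervals of size $M$ in turn, moving on when the next bag does not fit. Every interval left behind has load more than $(1-1/z)M$, so all bags fit. This gives (a). \qed

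\subsection{Proof of Lemma~\ref{lem:blocks}}

Let $a\subseteq A$ be a block of level $j$. It lies in one cell, so its pieces have a common type $(\gamma,\varphi)$, and in particular a common class.

Suppose that $u$ owns $a$. If $a$ lies in a box output by a node of $u$, then this node is a prefix of the owner list of every piece of $a$. So $u$ owns them all in the same slot. Otherwise $u$ owns $A$, and occupies the same slot $s$ in all pieces of $A$. It meets some $p\in a$, and by (H1) it owns $p$. Hence $\varphi(s)\ne\bot$, and $u$ occupies slot $\varphi(s)$ in every piece of $a$. This proves (A1).

Suppose that $u$ visits $a$ and owns some $p\in a$. Then $u$ does not own $A$, so $p$ passes through a working node of $u$. It does not leave this node inside a box, as $u$ would then own $a$. So it leaves in a bag, whose size has been increased by $g_j(u)$. All pieces of that bag end up in $a$. This proves the second sentence of the lemma. It also proves (A2) when $a$ is made of bags, since their total size is at most $M$. If $a=\{p\}$ comes from a plain box, then there is no such $u$, and $w(p)\le M$.

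For (A3), a vertex visits at most $z$ pieces of $\cP_j$. A vertex of $B_{j+1}$ outputs no bags. Any other vertex meets only one block of level $j+1$. So it has at most $z$ working nodes, and these output at most $5z^8$ bags. In both cases it visits at most $z+5z^8\le z^9$ blocks.

At level $0$ there are no bags, so every block consists of one edge. The head owns this piece, so it cannot visit the block, by the previous argument. The tail cannot own the block, by (A1). \qed

\subsection{Proof of Lemma~\ref{lem:refs}}

By Lemma~\ref{lem:blocks}, every reference of $u$ in $A$ comes from a piece that $u$ visits or from an output of one of its working nodes. So there are at most $z+5z^8\le z^9$ of them.

Fix a reference. For a box reference, let $p$ be any piece in the box. For a block reference, let $p$ be a piece of the block that is visited by $u$ or lies in a bag output by a working node of $u$. In all cases $u$ is adjacent to $p$ in $\Gamma_j$. Let $o_0,\dots,o_k$ be the placed objects that contain $p$, innermost first. Then $k\le d$ and the ranks increase.

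The address of the block of $p$, relative to $A$, consists of three parts. The highest $\log z$ bits name the cell. Then each $o_i$ has a \emph{segment}, formed by the positions $\ell$ for which $2^\ell$ is at least $r(o_i)$ and less than the size of the container of $o_i$. The remaining bits, below $\log r(o_0)$, are zeros. A block reference needs all segments. A reference to the box $o_{i_0}$ needs the segments with $i\ge i_0$.

Take a needed segment, and let $x$ be the anchor of its object $o_i$. Then $x$ is $p$ or a neighbor of $p$ in $\Gamma_j$. We claim that
\[
h(p),\ h(x),\ h(u)\le2z^6r(o_i).
\]
For $p$ this follows from $h(p)\le r(o_0)$. If $x\ne p$, then $o_i$ is output by a working node of $x$, and Lemma~\ref{lem:boxes}(a) applies. If $u$ visits $p$, then $h(u)\le h(p)$ by (H4). Otherwise a working node of $u$ outputs the referenced box or a bag. Its rank is at most $r(o_i)$, and Lemma~\ref{lem:boxes}(a) applies again.

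Consequently none of $u,p,x$ lies in $S_\ell$ when $2^\ell\ge\Lambda^8r(o_i)$. Each of them lies in only one set $X_\ell$. For all other such $\ell$ they are in the same $\ell$-component, so $\sigma_\ell(x)=\sigma_\ell(u)$. By Lemma~\ref{lem:place}(c), the segment agrees with the bits $\sigma_\ell(u)$, except in its lowest $8\log\Lambda$ positions, its highest $2\log\Lambda$ positions, and at most three others.

We record the cell, the lowest position of the needed segments, and all exceptional positions with their bits. For a box we also record the class and the slot. A position takes at most $\log\Lambda=21z^2$ bits, and there are at most $\sqrt z$ classes. The total is $O(d\log^2\Lambda)\le z^5$ bits. \qed

\subsection{Proof of Lemma~\ref{lem:size}}

Let $u\in B_j\setminus B_{j+1}$. It visits one block of level $j+1$, so its references of level $j$ take $O(z_j^{14})$ bits by Lemma~\ref{lem:refs}.

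For $i<j$, it has at most $z_{i+1}^9z_i^9$ references of level $i$, by (A3) and Lemma~\ref{lem:refs}. For $i=j-1$, each takes $O(z_{j-1}^5+\log z_j)$ bits including its index, for a total of at most $z_j^{10}$ bits. For $i\le j-2$, each takes $O(m_{i+1})$ bits when written in full. These levels together take $O(z_{j-1}^{30})\le z_j$ bits.

With the unary header and the delimiters, the total is $O(z_j^{14})\le z_j^{20}/16=m_j/16$. \qed

\subsection{Proof of Lemma~\ref{lem:decode}}

Let $p_i$ be the piece of level $i$ that contains $e$, and let $a_i$ be its block. Suppose that the test finds a box reference of level $i$. The box contains the address of $e$, so it contains $a_i$, and $p_i$ is one of its pieces. Hence $p_i$ has class $\gamma$, and $u$ occupies slot $s$ in $p_i$.

Each step of the test preserves this statement. Indeed, $a_{i-1}$ lies in a cell of $a_i$ that $\gamma$ reserves for the type of $p_{i-1}$, so $(\gamma',\varphi)$ is this type. In particular, $\varphi(s)=\bot$ exactly when $u$ does not own $p_{i-1}$. If the test accepts, then $u$ owns $p_0$, so it is the head of $e$.

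Conversely, let $u$ be the head of $e$. It owns $a_0$ and visits $a_{J+1}$. So for some $i$ it owns $a_i$ and visits $a_{i+1}$. Then $u\in B_i$, and $a_i$ lies in a box output by a working node of $u$. Hence the test finds some box reference. Whichever one it takes, $u$ owns the piece containing $e$ at that level. It meets all lower pieces containing $e$, and by (H1) it owns them too. So the test never encounters $\bot$, and it accepts. \qed

\end{document}
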